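# Huber's leverage conjectures and the sharp dimension condition for quantile regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a convex regression M-estimator with $p$ parameters and maximal leverage $h$. Huber conjectured that $hp\to0$ makes every linear contrast asymptotically normal, and suggested that $h\to0$ may suffice under symmetry. We prove the first statement for arbitrary designs and for a class of losses that includes the unsmoothed quantile loss. For quantile regression with balanced designs, this replaces the known condition $p^3/n\to0$ (up to logarithms) by $p^2/n\to0$, which we show is sharp. We disprove the second statement. For smooth bounded scores and for Huber's score, the correct threshold under symmetry is $h\log p\asymp1$. The main tool is an exact finite-sample identity obtained from a Jacobian determinant.

## 1. Introduction

Let $Y_i=x_i^T\beta+\varepsilon_i$, $1\le i\le n$, with independent errors. The design $X$, with rows $x_i^T$, is deterministic and has rank $p$. The design, the dimension and the contrasts below may depend on $n$. Put
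$$h_i=x_i^T(X^TX)^{-1}x_i,\qquad h=\max_i h_i\ge p/n .$$
A design is *balanced* if $h=O(p/n)$.

Fix a convex loss $\rho$ with right derivative $\psi$. Let $\hat\beta$ be any measurable choice of minimiser of $\sum_i\rho(Y_i-x_i^Tb)$, defined arbitrarily if there is none. Write
$$\gamma_i=-\tfrac{d}{dt}E\psi(\varepsilon_i-t)\big|_{t=0},\qquad A=\sum_i\gamma_ix_ix_i^T,\qquad \Sigma=\sum_iE\psi(\varepsilon_i)^2\,x_ix_i^T .$$
The question is when the classical limit theorem holds:
$$\frac{a^T(\hat\beta-\beta)}{(a^TA^{-1}\Sigma A^{-1}a)^{1/2}}\Rightarrow N(0,1)\quad\text{for every sequence }a\ne0. \tag{N}$$

For smooth $\psi$, Huber [1] proved (N) when $hp^2\to0$, and Yohai and Maronna [3] proved it when $hp^{3/2}\to0$. Huber [2, §7.4] then proposed the following two statements, the second more tentatively.

- **(H1)** $hp\to0$ is sufficient.
- **(H2)** If $\rho$ and the error law are symmetric, $h\to0$ is sufficient, as it is for least squares.

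### Previous results

*Smooth scores.* Portnoy [4] reached $(p\log n)^{3/2}/n\to0$ under further design conditions. Mammen [5] obtained expansions, with a bias term, when $hn^{1/3}(\log n)^{2/3}\to0$. Bai and Wu [6] proved normality when $p^2/n\to0$ for sufficiently smooth losses; see the account in [7]. So the smooth, balanced case of (H1) is essentially known, and we do not claim it as new.

*Discontinuous scores.* For quantile regression, the best general results we know require $p^3/n\to0$ up to logarithms. They are due to Welsh [8], He and Shao [9], Belloni et al. [10], and Pan and Zhou [11]. He, Pan, Tan and Zhou [12] reached $p^{8/3}/n\to0$ for a smoothed estimator and attributed the gain to smoothing.

*Special designs.* More is known for partition bases [13]. Recent work treats the slopes in panel quantile regression in the regime $hp\asymp1$ [14–16]. Results with $p\asymp n$ use random designs [17, 18], or strongly convex losses with further design conditions [19]. These do not cover arbitrary designs and contrasts.

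### New results

The following conditions involve fixed constants $\kappa\ge1$, $\delta_0>0$ and $z_-\le z_+$.

**(A)** For all $i$, we have $\gamma_i\in[1/\kappa,\kappa]$, $E\psi(\varepsilon_i)^2\ge1/\kappa$, $E\psi(\varepsilon_i)^4\le\kappa$, and
$$|E\psi(\varepsilon_i-t)+\gamma_it|\le\kappa t^2\qquad(|t|\le\delta_0).$$

**(B)** $\psi=\psi_1+\psi_2$, where $\psi_1$ is $\kappa$-Lipschitz. The function $\psi_2$ is nondecreasing, satisfies $|\psi_2|\le\kappa$, and is constant on $(-\infty,z_-)$ and on $(z_+,\infty)$. Unless $\psi_2=0$, each $\varepsilon_i$ has a density between $1/\kappa$ and $\kappa$ on $[z_--\delta_0,z_++\delta_0]$.

For the $\tau$-quantile loss, both conditions hold if $P(\varepsilon_i\le0)=\tau$ and, near $0$, the errors have densities that are uniformly Lipschitz and bounded away from zero. No moments of the errors are needed. For Lipschitz scores, including Huber's, (B) places no condition on the errors.

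**Theorem 1.** *Assume (A) and (B), and put $\varrho=\sqrt{hp}+h^{1/4}$. There is a constant $C$, depending only on the constants in (A) and (B), such that for every design, every $a\neq0$ and every $1\le M\le 1/(C\sqrt{hp})$,*
$$P\Big(\Big|a^T(\hat\beta-\beta)-a^TA^{-1}\sum_ix_i\psi(\varepsilon_i)\Big|>M^2\varrho\,\sqrt{a^T(X^TX)^{-1}a}\Big)\le \frac{C}{M^2}.$$
*In particular, $hp\to0$ implies (N).*

Thus ordinary quantile regression satisfies (N) for every balanced design with $p^2/n\to0$. Random designs are covered by conditioning on $X$.

**Theorem 2.** *Let $\rho$ be even and let the errors be i.i.d. with a fixed symmetric law. Assume one of the following.*

- *(S1) $\psi$ is bounded, $\psi'$ is Lipschitz, $E\psi'(\varepsilon_1)>0$ and $E\psi(\varepsilon_1)^2>0$.*
- *(S2) $\psi(t)=\max(-k,\min(t,k))$ with $k>0$, and the errors have a density bounded away from zero on a neighbourhood of $[-k,k]$.*

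*Then there is $c_0>0$ such that (N) holds whenever $h\to0$ and $h\log p\le c_0$.*

For balanced designs this allows $p$ of order $n/\log n$. The condition in [5] allows about $n^{2/3}$.

One design shows that both theorems are sharp. It is a one-way layout with one extra observation. For even $m$, let
$$Y_{jl}=\beta_j+\varepsilon_{jl}\quad(j\le p,\ l\le m),\qquad Y_0=u^T\beta+\varepsilon_0,\qquad u=p^{-1/2}(1,\dots,1)^T. \tag{1}$$
Here $X^TX=mI+uu^T$. Hence all leverages lie in $[1/(m+1),1/m]$, and $u^T(X^TX)^{-1}u=1/(m+1)$. Put $T=u^T(\hat\beta-\beta)$.

**Theorem 3.** *In design (1), let the errors be i.i.d. and symmetric, and let $m\to\infty$.*

*(a) Let $\rho(t)=|t|$, and let the errors have a density $f$ that is continuous and positive near $0$. If $p/m\to\lambda\in(0,\infty)$, then $hp\to\lambda$ and*
$$2f(0)\sqrt m\,T\Rightarrow Z+\sqrt\lambda\,S,$$
*where $Z\sim N(0,1)$ and $S$ is an independent uniform sign. No centring and scaling of $T$ has a nondegenerate normal limit.*

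*(b) Let $\psi$ be odd, continuous, positive on $(0,\infty)$ and constant on $[k,\infty)$. Suppose $E\varepsilon_0^2<\infty$ and $q=P(\varepsilon_0>k+1)>0$. If $p=\lceil m^2q^{-2m}\rceil$, then $h\to0$, $h\log p\to2\log(1/q)$, and*
$$P(T=\varepsilon_0)\to1 .$$

Part (b) disproves (H2), both for Huber's score and for infinitely smooth bounded scores. With Gaussian errors, the contrast is not even consistent. With logistic errors, no centring and scaling makes it asymptotically normal.

### Method

Our starting point is the treatment of local M-estimators by Lu, Tang and Cheng [20], which builds on Pollard [21]. They require smoothness only of the *expected* score. They split the objective into its mean, a linear term and a centred remainder, and use convexity to pass to the minimiser. We use this scheme to localise the estimator (Lemma 6).

In growing dimension, bounding the score remainder uniformly over the parameter is too costly when $\psi$ has jumps. We instead control it at the estimator itself, through an exact identity (Lemma 4).

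### Conventions

By equivariance, in Sections 2–4 we take $\beta=0$ and $X^TX=I_p$. Then $\|x_i\|^2=h_i$ and $\sum_i h_i=p$. Put $e_i=\psi(\varepsilon_i)$. The norm $\|\cdot\|$ is the Euclidean or operator norm. Constants $C$ do not depend on the design and may change from line to line.

For independent centred random vectors $\xi_i$, expanding the fourth power gives
$$E\Big\|\sum_i\xi_i\Big\|^4\le3\Big(\sum_i(E\|\xi_i\|^4)^{1/2}\Big)^2. \tag{2}$$

## 2. An exact identity

Bounded random variables $Z_1,\dots,Z_n$ form a *multiplicative system* if
$$E\prod_i(1+t_iZ_i)=1\quad\text{for all }t\in\mathbb R^n.$$
Such variables are centred and uncorrelated. If $|Z_i|\le K$, convexity gives $e^{s_iZ_i}\le\cosh(s_iK)\,(1+Z_i\tanh(s_iK)/K)$. Therefore, as in Azuma [22], $E\exp(\sum_i s_iZ_i)\le\exp(K^2\|s\|^2/2)$. In particular,
$$\Big\|\sum_is_iZ_i\Big\|_{L^2}^2=\sum_is_i^2EZ_i^2,\qquad \Big\|\sum_is_iZ_i\Big\|_{L^4}\le CK\|s\|. \tag{3}$$

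**Lemma 4.** *Let $\rho$ be smooth and convex, $\eta>0$ and $c\in\mathbb R^p$. Let $U$ be uniform on $[0,1]^n$, and let $\varepsilon_i=Q_i(U_i)$ with each $Q_i$ Lipschitz. Let $b$ minimise*
$$\sum_i\rho(\varepsilon_i-x_i^Tb)-c^Tb+\tfrac\eta2\|b\|^2,$$
*and put $v=Xb$. On an extended probability space there are $I_1,\dots,I_n\in\{0,1\}$ with the following property. For all $C^1$ functions $G_i(u,t)$ on $[0,1]\times\mathbb R$ that vanish at $u=0$ and $u=1$, the variables*
$$Z_i=\partial_uG_i(U_i,v_i)+I_i\,Q_i'(U_i)\,\partial_tG_i(U_i,v_i)$$
*form a multiplicative system.*

The proof combines the volume-polynomial argument of Milnor [23] with a determinantal random set (see [24]). The resulting orthogonality is related to the second-order Stein formula of Bellec and Zhang [25].

*Proof.* Let $D=\operatorname{diag}(\psi'(\varepsilon_i-v_i))\ge0$. The first-order condition is $X^T\psi(\varepsilon-Xb)=\eta b-c$. By the implicit function theorem, $v$ is a smooth function of $\varepsilon$, with Jacobian
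$$J=X(\eta I+X^TDX)^{-1}X^TD .$$
Let $X_B$ consist of the rows of $X$ indexed by $B$. Expansion in principal minors gives
$$\det(\eta I+X^T\operatorname{diag}(z)X)=\sum_{B\subset\{1,\dots,n\}}\eta^{p-|B|}\det(X_BX_B^T)\prod_{i\in B}z_i .$$
Given $U$, draw $B$ with probability proportional to the corresponding term at $z_i=D_{ii}$. Put $I_i=1\{i\in B\}$. For $W=\operatorname{diag}(w)$ we then have
$$\det(I+WJ)=\frac{\det(\eta I+X^TD(I+W)X)}{\det(\eta I+X^TDX)}=E\Big[\prod_i(1+w_iI_i)\,\Big|\,U\Big]. \tag{4}$$

Define the Lipschitz map $g:[0,1]^n\to\mathbb R^n$ by $g_i(u)=G_i(u_i,v_i)$. Almost everywhere,
$$\nabla g=\operatorname{diag}(\partial_uG_i)+\operatorname{diag}(\partial_tG_i)\,J\operatorname{diag}(Q_i').$$
Let $\tau\in\mathbb R^n$ be small. Factor out $\prod_i(1+\tau_i\partial_uG_i)$ and apply (4) with $w_i=\tau_iQ_i'\partial_tG_i/(1+\tau_i\partial_uG_i)$. This gives
$$\det(I+\operatorname{diag}(\tau)\nabla g(U))=E\Big[\prod_i(1+\tau_iZ_i)\,\Big|\,U\Big]. \tag{5}$$

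Extend $g$ to $\mathbb R^n$ by composing with the nearest-point projection onto the cube. For small $\tau$, the map $\Phi(u)=u+\operatorname{diag}(\tau)g(u)$ is a bi-Lipschitz bijection of $\mathbb R^n$, by the contraction principle. Its Jacobian determinant is positive almost everywhere.

Since $g_i$ vanishes on the faces $u_i\in\{0,1\}$, we have $|g_i(u)|\le \operatorname{Lip}(g)\min(u_i,1-u_i)$ on the cube. So $\Phi$ maps the cube into itself. If $u_i\notin[0,1]$, then $\Phi_i(u)=u_i$, so $\Phi$ also maps the complement into itself. Hence $\Phi$ maps the cube onto itself.

By change of variables, the left side of (5) has mean $1$. The polynomial $E\prod_i(1+\tau_iZ_i)$ thus equals $1$ near $\tau=0$, and therefore everywhere. ∎

## 3. Proof of Theorem 1

Put $\delta=\min(\delta_0/4,\,1/(4\kappa^2))$ and $r_0=\delta/\sqrt h$. Then $\|b\|\le r_0$ implies $\max_i|x_i^Tb|\le\delta$. By taking $C\ge1/\delta$ in the theorem, we may assume $M\sqrt p\le r_0$. In particular, $hp\le1$.

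Fix a smooth odd function $\chi$, with bounded second derivative, such that
$$\chi(t)=t\ \ (|t|\le\delta),\qquad 0\le\chi'\le1,\qquad|\chi|\le2\delta. \tag{6}$$
Let $\lambda_i(t)=E[\psi(\varepsilon_i-t)-\psi(\varepsilon_i)]$. For $\|c\|\le\sqrt h$ and $0\le\eta\le h$, set
$$L_{c,\eta}(b)=\sum_i[\rho(\varepsilon_i-x_i^Tb)-\rho(\varepsilon_i)]-c^Tb+\tfrac\eta2\|b\|^2 .$$
The tilt $c$ and the ridge $\eta$ will let us handle nonunique minimisers.

### 3.1 Localisation

**Lemma 5.** *Let $\phi_i$ be independent random $C$-Lipschitz functions on $[-\delta,\delta]$ with $\phi_i(0)=0$. For $s\in\mathbb R^n$ and $r\le r_0$,*
$$\Big\|\sup_{\|b\|\le r}\Big|\sum_is_i(\phi_i-E\phi_i)(x_i^Tb)\Big|\Big\|_{L^4}\le Cr\Big(\sum_is_i^2h_i\Big)^{1/2}.$$

*Proof.* Drop the terms with $s_i=0$ and symmetrise with independent signs $\sigma_i$. The contraction inequality [26, Theorem 4.12] implies that, for $1$-Lipschitz functions $f_i$ vanishing at $0$ and a bounded set $\mathcal T\subset\mathbb R^n$,
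$$\Big\|\sup_{t\in\mathcal T}\Big|\sum_i\sigma_if_i(t_i)\Big|\Big\|_{L^4}\le2\Big\|\sup_{t\in\mathcal T}\Big|\sum_i\sigma_it_i\Big|\Big\|_{L^4}.$$
Apply it, conditionally on the $\phi_i$, with $f_i(t)=s_i\phi_i(t/s_i)/C$ and $t_i=s_ix_i^Tb$. The resulting supremum is $r\|\sum_i\sigma_is_ix_i\|$. Now use (2). ∎

**Lemma 6.** *For $0<r\le r_0$, the following holds with probability at least $1-Cp^2/r^4$. Every $L_{c,\eta}$ has a minimiser, and all its minimisers have norm less than $r$.*

*Proof.* Let $\phi_i(t)=\int_0^t[\psi(\varepsilon_i)-\psi(\varepsilon_i-w)]\,dw$. By (B), it is $C$-Lipschitz on $[-\delta,\delta]$. By (A), $E\phi_i(t)\ge t^2/(4\kappa)$ there. We have
$$L_{0,0}(b)=\sum_i(E\phi_i)(x_i^Tb)-b^TX^Te+\sum_i(\phi_i-E\phi_i)(x_i^Tb).$$
On the sphere $\|b\|=r$, therefore,
$$L_{c,\eta}(b)\ge\frac{r^2}{4\kappa}-\Big[r\sqrt h+r\|X^Te\|+\sup_{\|b\|\le r}\Big|\sum_i(\phi_i-E\phi_i)(x_i^Tb)\Big|\Big].$$
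By (2) and Lemma 5, the bracket has $L^4$ norm at most $Cr\sqrt p$. By Markov's inequality, with the stated probability every $L_{c,\eta}$ is positive on the sphere. Since $L_{c,\eta}$ is convex and vanishes at $0$, the claim follows. ∎

### 3.2 The score remainder at the minimiser

Fix $c$ and $\eta>0$. Let $b$ be the unique minimiser of $L_{c,\eta}$, and put
$$v=Xb,\qquad \zeta=\eta b-c-\sum_ix_i\,[e_i+\lambda_i(v_i)],\qquad\omega=\max_iE|\chi(v_i)| .$$

**Proposition 7.** *For every unit vector $a$ and every $r\le r_0$,*
$$\|a^T\zeta\,1_{\{\|b\|<r\}}\|_{L^4}\le C,\qquad\|a^T\zeta\,1_{\{\|b\|<r\}}\|_{L^2}\le C(r\sqrt h+\sqrt\omega).$$

*Proof.* Only (B) is used. In Steps 1–3 we replace $\rho,\psi,\psi_1,\psi_2$ by their convolutions with a smooth probability density supported in $[-\nu,\nu]$, where $\nu\le\delta$. We redefine $b,e_i,\lambda_i,\zeta,\omega$ accordingly. All constants are independent of $\nu$.

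With $s=Xa$, a unit vector, the first-order condition gives
$$a^T\zeta=\sum_is_i[\psi(\varepsilon_i-v_i)-\psi(\varepsilon_i)-\lambda_i(v_i)]. \tag{7}$$
If $\psi_2=0$, Lemma 5 gives both bounds and we pass to Step 4. Assume $\psi_2\neq0$.

*Step 1: test functions.* Let $\mathcal J=[z_--4\delta,z_++4\delta]$ and $\theta_i=1\{\varepsilon_i\in\mathcal J\}$. Given $\theta_i=1$, the density of $\varepsilon_i$ on $\mathcal J$ lies between $1/C$ and $C$. So its quantile function $Q_i$ is $C$-Lipschitz.

Realise the errors from independent variables $\theta_i,U_i,\varepsilon_i^\circ$, with $U_i$ uniform on $[0,1]$. Take $\varepsilon_i=Q_i(U_i)$ if $\theta_i=1$, and $\varepsilon_i=\varepsilon_i^\circ$ otherwise.

Let $\Delta(y,t)=\psi_2(y-t)-\psi_2(y)$. For $k=1,2$ define
$$m_{ik}(t)=\int_0^1\Delta(Q_i(w),t)^k\,dw,\qquad G_{ik}(u,t)=\int_0^u\Delta(Q_i(w),\chi(t))^k\,dw-u\,m_{ik}(\chi(t)).$$
Also define $G_{i0}(u,t)=u(1-u)\chi(t)$. All the $G_{ik}$ are $C^1$ and vanish at $u=0,1$.

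For $|t|\le2\delta$, put $K_t(w)=\partial_t[\Delta(Q_i(w),t)^k]$. Then $|K_t(w)|\le C\psi_2'(Q_i(w)-t)$, which has two consequences.

- We have $\int_0^1|K_t|\le C$, because the conditional density is bounded and $\int\psi_2'\le2\kappa$. Hence $m_{ik}$ is $C$-Lipschitz on $[-2\delta,2\delta]$. It also vanishes at $0$.
- We have $K_t(w)=0$ when $Q_i(w)$ is within $\delta$ of an endpoint of $\mathcal J$. This holds whenever $\min(w,1-w)\le1/C$.

It follows that, for $k=1,2$,
$$|\partial_tG_{ik}(u,t)|=\chi'(t)\Big|(1-u)\int_0^uK_{\chi(t)}-u\int_u^1K_{\chi(t)}\Big|\le Cu(1-u)\chi'(t). \tag{8}$$

*Step 2: three multiplicative systems.* Condition on $(\theta,\varepsilon^\circ)$. Apply Lemma 4 to the functions $\theta_iG_{ik}$, using the constant map $\varepsilon_i^\circ$ in place of $Q_i$ when $\theta_i=0$. For each $k=0,1,2$ we obtain a multiplicative system $(Z_{ik})_i$. It remains multiplicative after the conditioning is removed.

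Put
$$\bar v_i=\chi(v_i),\qquad W_i=\theta_iI_iQ_i'(U_i)U_i(1-U_i)\chi'(v_i)\in[0,C].$$
By the definition of $Z_{ik}$ and (8),
$$Z_{i0}=\theta_i(1-2U_i)\bar v_i+W_i, \tag{9}$$
$$\big|Z_{ik}-\theta_i[\Delta(\varepsilon_i,\bar v_i)^k-m_{ik}(\bar v_i)]\big|\le CW_i\qquad(k=1,2). \tag{10}$$
In particular, $|Z_{ik}|\le C$.

The identity $EZ_{i0}=0$ gives $EW_i\le\omega$. The identity $EZ_{i2}=0$ then gives $E\theta_i\Delta(\varepsilon_i,\bar v_i)^2\le C\omega$. Hence $EZ_{i0}^2+EZ_{i1}^2\le C\omega$. By (3),
$$\sum_is_iZ_{i1}\ \text{ and }\ \sum_i|s_i|Z_{i0}\quad\text{have $L^4$ norm at most $C$ and $L^2$ norm at most $C\sqrt\omega$.} \tag{11}$$

*Step 3: the bounds for the smoothed loss.* Let
$$\phi_i(t)=\psi_1(\varepsilon_i-t)-\psi_1(\varepsilon_i)+\theta_im_{i1}(t).$$
These functions satisfy the hypotheses of Lemma 5. For $|t|\le\delta$, we have $\Delta(\varepsilon_i,t)=0$ when $\theta_i=0$, so $E\phi_i(t)=\lambda_i(t)$.

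On $\{\|b\|<r\}$ we have $\bar v=v$, and the bracket in (7) equals
$$\theta_i[\Delta(\varepsilon_i,v_i)-m_{i1}(v_i)]+(\phi_i-E\phi_i)(v_i).$$
On this event, (10) and (9) give
$$|a^T\zeta|\le\Big|\sum_is_iZ_{i1}\Big|+C\sum_i|s_i|W_i+\Big|\sum_is_i(\phi_i-E\phi_i)(v_i)\Big|,$$
$$\sum_i|s_i|W_i\le\Big|\sum_i|s_i|Z_{i0}\Big|+r\Big\|\sum_i|s_i|\theta_i(2U_i-1)x_i\Big\| .$$
Restricted to the event, the last term in each display has $L^4$ norm at most $Cr\sqrt h\le C$. This follows from Lemma 5 and from (2), respectively. Together with (11), it proves both bounds.

*Step 4: removing the smoothing.* Let $\nu\to0$, with the design, $c$ and $\eta$ fixed. The strongly convex objectives converge locally uniformly, so their minimisers converge. Hence $\omega$ converges too.

For each $|t|\le\delta$, condition (B) shows that $\psi$ is almost surely continuous at $\varepsilon_i-t$. So the smoothed $e_i$ converge almost surely, and the smoothed $\lambda_i$ converge pointwise on $[-\delta,\delta]$. The latter convergence is uniform, because these functions are uniformly Lipschitz.

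Thus $\zeta$ converges almost surely on $\{\|b\|<r\}$. On this event the smoothed minimisers eventually have norm less than $r$. Fatou's lemma completes the proof. ∎

### 3.3 Linearising the expected score

Let $\mathcal E=\{\|b\|<r_0\}$ and $q_i=\lambda_i(v_i)+\gamma_iv_i$. The definition of $\zeta$ says that $b=b'+b''$, where
$$b'=A^{-1}(X^Te+\zeta+c-\eta b),\qquad b''=A^{-1}X^Tq. \tag{12}$$
We have $\|A^{-1}\|\le\kappa$. On $\mathcal E$ we also have $|q_i|\le\kappa v_i^2$ and $\|c-\eta b\|\le2\sqrt h$.

By (2) and the $L^4$ bound in Proposition 7,
$$E[(x_j^Tb')^4\,1_{\mathcal E}]\le Ch_j^2 .$$
On $\mathcal E$,
$$v_j^2\le(x_j^Tb')^2+2|v_j||x_j^Tb''|\le(x_j^Tb')^2+2\delta|x_j^Tb''| .$$
Therefore
$$\|b''\|\le\kappa\|q\|\le\kappa^2\Big(\sum_j(x_j^Tb')^4\Big)^{1/2}+2\delta\kappa^2\|b''\| .$$
Since $2\delta\kappa^2\le\frac12$, we obtain
$$E[\|b''\|^21_{\mathcal E}]\le C\sum_jh_j^2\le Chp. \tag{13}$$

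These bounds give $E[|v_j|1_{\mathcal E}]\le C\sqrt h$. Lemma 6 gives $P(\mathcal E^c)\le C(hp)^2$. Hence $\omega\le C\sqrt h+C(hp)^2$, and $\sqrt\omega\le C\varrho$.

Fix a unit vector $a$ and write $\ell=a^TA^{-1}X^Te$. Combine (12), (13) and the $L^2$ bound in Proposition 7 with $r=M\sqrt p$. This gives
$$\|(a^Tb-\ell)\,1_{\{\|b\|<M\sqrt p\}}\|_{L^2}\le CM\varrho .$$
By Chebyshev's inequality and Lemma 6,
$$P(|a^Tb-\ell|>M^2\varrho)\le C/M^2, \tag{14}$$
uniformly in $\|c\|\le\sqrt h$ and $0<\eta\le h$.

### 3.4 Passing to every minimiser

Take $c=\sqrt h\,a$, and let $b_j$ minimise $L_{c,h/j}$. Work on the event of Lemma 6 with $r=r_0$. Its complement has probability at most $C/M^4$.

On this event the sequence $(b_j)$ is bounded, and each of its limit points $b_*$ minimises $L_{c,0}$. Adding the inequalities
$$L_{c,0}(b_*)\le L_{c,0}(\hat\beta),\qquad L_{0,0}(\hat\beta)\le L_{0,0}(b_*)$$
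gives $a^T\hat\beta\le a^Tb_*$. So $a^T\hat\beta\le\liminf_ja^Tb_j$. By (14) and Fatou's lemma,
$$P(a^T\hat\beta-\ell>M^2\varrho)\le C/M^2.$$
The same argument for $-a$ proves the inequality in Theorem 1.

Finally, $\ell=\sum_is_ie_i$ with $s=XA^{-1}a$. Here $1/\kappa\le\|s\|\le\kappa$ and $\max_i|s_i|\le\kappa\sqrt h$. If $hp\to0$, then $\varrho\to0$, and Lyapunov's theorem gives (N). ∎

## 4. Proof of Theorem 2

### 4.1 A modified estimating equation

Put $\gamma=E\psi'(\varepsilon_1)>0$. For $\delta>0$, define the even function
$$d(y)=\min\Big(1,\min_{|x-y|\le2\delta}\psi'(x)\Big)\ \text{ under (S1)},\qquad d(y)=1\{|y|<k-2\delta\}\ \text{ under (S2)}.$$
Choose $\delta$ so small that $\mu=Ed(\varepsilon_1)>0$. Under (S2), also require that the density be bounded away from zero on $[-k-3\delta,k+3\delta]$.

Take $\chi$ as in (6) for this $\delta$, and put
$$\Psi(y,t)=\psi(y-\chi(t))-(t-\chi(t)).$$
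Then $\Psi(y,t)=\psi(y-t)$ for $|t|\le\delta$, and $\Psi(-y,-t)=-\Psi(y,t)$. Since $0\le\chi'\le1$, every difference quotient of $t\mapsto-\Psi(y,t)$ lies in $[d(y),C]$.

Let
$$\mathcal G=\Big\{\lambda_{\min}\Big(\sum_id(\varepsilon_i)x_ix_i^T\Big)>\mu/2\Big\}.$$
The summands are independent and positive semidefinite, with norm at most $h$. Their sum has mean $\mu I_p$. The matrix Chernoff bound [27] therefore gives
$$P(\mathcal G^c)\le p\,e^{-\mu/(8h)}. \tag{15}$$
We take $c_0\le\mu/16$, so this tends to zero.

On $\mathcal G$, the map $b\mapsto-\sum_ix_i\Psi(\varepsilon_i,x_i^Tb)$ is the gradient of a $(\mu/2)$-strongly convex function. Let $b$ be its unique zero, and let $v=Xb$. Both are odd functions of $\varepsilon$.

For a unit vector $a$, put
$$s=Xa,\qquad R=\gamma\,s^Tv-s^Te,\qquad V=\Big\|\sum_i(\gamma-\psi'(\varepsilon_i))s_ix_i\Big\| .$$
Note that $EV^2\le Ch$. We will prove that, for small $h$ and uniformly in $a$,
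$$P(\mathcal G,\ |a^Tb|\ge t)\le2e^{-t^2/C}\quad(t>0), \tag{16}$$
$$E[R^21_{\mathcal G}]\to0. \tag{17}$$

These imply the theorem. By (16), there is $c_1>0$ such that, for small $h$,
$$P(\mathcal G,\ \max_j|v_j|\ge\delta)\le2\sum_{j:h_j>0}e^{-c_1/h_j}\le\frac{2p}h\,e^{-c_1/h}.$$
The last step uses $\sum_jh_j=p$ and the fact that $x^{-1}e^{-c_1/x}$ increases on $(0,c_1]$. The bound tends to zero if also $c_0\le c_1/2$.

On $\mathcal G\cap\{\max_j|v_j|<\delta\}$, the modified and original equations agree near $b$. So $b$ is a strict local minimiser of the original convex objective, and hence $b=\hat\beta$. Now (17) and Lyapunov's theorem give (N).

### 4.2 Proof of (16) and (17) under (S1)

Write $\varepsilon_i=\sigma_i|\varepsilon_i|$ with independent uniform signs. The event $\mathcal G$ depends only on the $|\varepsilon_i|$. Condition on these, and suppose that $\mathcal G$ holds.

For a function $F$ of the signs, let $\Delta_iF$ be its change when $\sigma_i$ is flipped. We use two standard inequalities [28, Chapters 3 and 5]:

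- $\operatorname{Var}F\le\frac14E\sum_i(\Delta_iF)^2$.
- If $\sum_i(\Delta_iF)^2\le B$ everywhere, then $P(|F-EF|\ge t)\le2e^{-t^2/B}$.

Fix the signs. Put $w^i=\Delta_iv\in\mathbb R^n$ and
$$\xi_i=\Psi(-\varepsilon_i,v_i+w^i_i)-\Psi(\varepsilon_i,v_i+w^i_i).$$
Since $\psi$ is bounded, $|\xi_i|\le C$. Subtracting the estimating equations before and after the flip gives
$$\sum_jx_j[\Psi(\varepsilon_j,v_j)-\Psi(\varepsilon_j,v_j+w^i_j)]=x_i\xi_i. \tag{18}$$
Take the inner product with $\Delta_ib$. This gives $(\mu/2)\|w^i\|^2\le C\sqrt h\,\|w^i\|$, so $\|w^i\|^2\le Ch$.

Define
$$D=\operatorname{diag}(-\partial_t\Psi(\varepsilon_j,v_j)),\qquad K=X(X^TDX)^{-1}X^T,\qquad N_{ij}=(w^i_j)^2 .$$
Then $\|Ky\|\le C\|X^Ty\|$ for all $y\in\mathbb R^n$. Under (S1), $\psi'$ is bounded and Lipschitz, so $\partial_t\Psi$ is uniformly Lipschitz in $t$. Taylor expansion of (18) gives
$$y^Tw^i=(Ky)_i\xi_i+r_i(y),\qquad|r_i(y)|\le C\sum_jN_{ij}|(Ky)_j|. \tag{19}$$
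Consequently,
$$\sum_i(y^Tw^i)^2\le C(1+\|N\|)^2\|X^Ty\|^2. \tag{20}$$

The row sums of $N$ are at most $Ch$. Taking coordinate vectors $y$ in (20) shows that its column sums are at most $Ch(1+\|N\|)^2$. Schur's test gives $\|N\|\le Ch(1+\|N\|)$. Hence $\|N\|\le Ch$ for small $h$.

Now (20) with $y=s$ gives $\sum_i(\Delta_i\,a^Tb)^2\le C$. Since $a^Tb$ is odd in the signs, its conditional mean is zero. This proves (16).

For (17), use (19) to write
$$\Delta_iR=(\gamma Ks-s)_i\,\xi_i+s_i(\xi_i+2e_i)+\gamma\,r_i(s).$$
We have $KDs=s$ and $|D_{jj}-\psi'(\varepsilon_j)|\le C|v_j|$. Thus
$$\|\gamma Ks-s\|^2=\|K(\gamma I-D)s\|^2\le CV^2+C\sum_js_j^2v_j^2 .$$
Also $|\xi_i+2e_i|\le C(|v_i|+\sqrt h)$ and $\sum_ir_i(s)^2\le Ch^2$. By (16), $E[v_j^21_{\mathcal G}]\le Ch$. Since $R$ is odd in the signs, the variance inequality gives $E[R^21_{\mathcal G}]\le Ch$.

### 4.3 Proof of (16) and (17) under (S2)

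Clip the errors at $\pm(k+3\delta)$. This does not change $\Psi(\varepsilon_i,\cdot)$, $d(\varepsilon_i)$, $e_i$ or $\psi'(\varepsilon_i)$. The clipped errors have a Lipschitz quantile function. So we may write $\varepsilon_i=Q(g_i)$, where $g$ is a standard Gaussian vector and $Q$ is odd and Lipschitz. As a set of values of $g$, the event $\mathcal G$ is symmetric. It is also open, since $d$ is lower semicontinuous.

Take $g,\tilde g\in\mathcal G$, and mark quantities at $\tilde g$ by a tilde. Subtracting the estimating equations gives
$$X^TD(\tilde v-v)=X^TD^*(\tilde\varepsilon-\varepsilon). \tag{21}$$
Here $D$ and $D^*$ are diagonal. The entry $D_{ii}\in[d(\varepsilon_i),C]$ is a difference quotient of $-\Psi(\varepsilon_i,\cdot)$, and $D^*_{ii}\in[0,1]$ is a difference quotient of $\Psi(\cdot,\tilde v_i)$. Hence $\|\tilde b-b\|\le C\|\tilde g-g\|$.

Thus $a^Tb$ and $R$ are odd $C$-Lipschitz functions on $\mathcal G$. Extend them to $C$-Lipschitz functions on $\mathbb R^n$ and take odd parts. The extensions have mean zero.

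For an $L$-Lipschitz function $F$ with $EF(g)=0$, the Gaussian concentration and Poincaré inequalities [28] state that
$$P(|F|\ge t)\le2e^{-t^2/(2L^2)},\qquad EF^2\le E\|\nabla F\|^2.$$
The first proves (16).

At $g\in\mathcal G$, call an index $i$ *regular* if $|v_i|<\min(\delta,\,\big||\varepsilon_i|-k\big|)$. If $i$ is regular and $\tilde g$ is close to $g$, all relevant arguments lie in one linear piece of $\psi$. We may then take
$$D_{ii}=D^*_{ii}=\psi'(\varepsilon_i),\qquad\text{and we have}\qquad \tilde e_i-e_i=\psi'(\varepsilon_i)(\tilde\varepsilon_i-\varepsilon_i).$$
By (21),
$$\tilde R-R=s^T(\gamma I-D)(\tilde v-v)+s^T[D^*(\tilde\varepsilon-\varepsilon)-(\tilde e-e)] .$$
Therefore, almost everywhere on $\mathcal G$,
$$\|\nabla R\|^2\le CV^2+C\sum_{i\text{ not regular}}s_i^2 .$$
For small $h$, (16) gives, uniformly in $i$,
$$P(\mathcal G,\ i\text{ not regular})\le P(\mathcal G,\ |v_i|\ge h^{1/4})+P\big(\big||\varepsilon_1|-k\big|\le h^{1/4}\big)\to0 .$$
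Off $\mathcal G$, the gradient of the extension is bounded by $C$, and $P(\mathcal G^c)\to0$ by (15). The Poincaré inequality now gives (17). ∎

## 5. Proof of Theorem 3

Take $\beta=0$. Let $L_j(t)=\sum_l\rho(\varepsilon_{jl}-t)$, and let $[b_j^-,b_j^+]$ be its interval of minimisers. The full objective is
$$\sum_jL_j(b_j)+\rho(\varepsilon_0-u^Tb).$$
The pairs $(b_j^-,b_j^+)$ are i.i.d. and independent of $\varepsilon_0$. By symmetry, each has the same law as $(-b_j^+,-b_j^-)$.

**(a)** Here $b_j^\pm$ are the two middle order statistics of group $j$. Represent them as $F^{-1}$ applied to uniform order statistics, where $F$ is the error distribution function.

Since $p=O(m)$, Hoeffding's inequality shows that all these uniform order statistics lie in any fixed neighbourhood of $1/2$ with probability tending to one. In finding their limit laws we may therefore modify $F^{-1}$ away from $1/2$, so that it is Lipschitz and odd about $1/2$.

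Put
$$\alpha_j=\sqrt m\,(b_j^++b_j^-)/2,\qquad w_j=m(b_j^+-b_j^-)/2.$$
Uniform order statistics have beta laws, and their spacings are $\mathrm{Beta}(1,m)$. Together with the delta method, this gives two facts.

- The variable $\alpha_j$ is symmetric, has bounded fourth moment, and converges in law to $N(0,1/(4f(0)^2))$.
- The variable $w_j$ has bounded second moment and converges in law to an exponential variable with mean $1/(2f(0))$.

By Lyapunov's theorem and Chebyshev's inequality,
$$2f(0)\sqrt m\,u^Tb^\pm=2f(0)\Big[\frac1{\sqrt p}\sum_j\alpha_j\pm\sqrt{\frac pm}\,\frac1p\sum_jw_j\Big]\Rightarrow Z\pm\sqrt\lambda. \tag{22}$$
In particular, $u^Tb^\pm\to0$ in probability.

Suppose $\varepsilon_0>u^Tb^+$. The objective is at least
$$\varepsilon_0+\sum_j[L_j(b_j)-p^{-1/2}b_j],$$
with equality at $b=b^+$. The slope of $L_j$ is at most $0$ to the left of $b_j^+$ and at least $2$ to its right. So each bracket is uniquely minimised at $b_j^+$, and $b^+$ is the unique minimiser of the objective. Likewise, $\hat\beta=b^-$ if $\varepsilon_0<u^Tb^-$.

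Hence, with probability tending to one, $\hat\beta=b^{\operatorname{sign}(\varepsilon_0)}$. Independence and (22) give the stated limit.

This limit has fourth cumulant $-2\lambda^2\ne0$, so it is not normal. By convergence of types, no other centring and scaling gives a nondegenerate normal limit.

**(b)** With probability at least $q^m$, half the errors in group $j$ exceed $k+1$ and the other half are below $-k-1$. In that case $L_j$ is constant on $[-1,1]$, so $b_j^+-b_j^-\ge2$. Hence
$$Eb_j^+=\tfrac12E(b_j^+-b_j^-)\ge q^m .$$
Also $|b_j^+|\le\max_l|\varepsilon_{jl}|$, so $\operatorname{Var}b_j^+\le mE\varepsilon_0^2$.

Thus $u^Tb^+$ has mean at least $\sqrt p\,q^m\ge m$ and variance $O(m)$. It tends to $+\infty$ in probability. By symmetry, $u^Tb^-\to-\infty$ in probability.

With probability tending to one, therefore, some $b\in\prod_j[b_j^-,b_j^+]$ satisfies $u^Tb=\varepsilon_0$. This $b$ minimises each $L_j$ and the last term of the objective simultaneously. Every minimiser of the objective must then do the same. Since $\rho$ has its unique minimum at $0$, we get $u^T\hat\beta=\varepsilon_0$. ∎

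## 6. Scope

The thresholds are sharp as conditions on $(h,p)$ that apply to all designs, and they remain sharp among balanced designs. Particular designs and contrasts can do better. Theorems 2 and 3(b) locate the symmetric threshold at $h\log p\asymp1$ but do not determine the critical constant. Throughout, the errors are independent and no scale parameter is estimated.
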